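\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Tb}{\bar\Theta}
\newcommand{\Cr}{C^*_r}

\begin{document}

\title{The Baum--Connes Conjecture fails for $2$-dimensional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group $\Gamma$ with a $2$-dimensional classifying space whose Baum--Connes assembly map is not rationally injective in degree $0$ and is surjective in neither degree. This answers questions of Bettaieb, Matthey and Valette. As an application, the Kadison--Kaplansky Conjecture fails for the fundamental group of a finite aspherical $2$-complex. Our groups are presented by abelian covers of labelled graphs. In place of small cancellation, we use a counting inequality for commutator relations together with planar separators.
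\end{abstract}

\maketitle

\part{Introduction}

\section{Statement of the main results}

A group is \emph{$2$-dimensional} if it is the fundamental group of an aspherical CW-complex of dimension at most $2$. For such a group $\Gamma$, Bettaieb, Matthey and Valette \cite[Section 12]{BMV} identified the Baum--Connes assembly map \cite{BCH} with a pair of explicit homomorphisms
\[
\beta_{\rm ev}\colon\Z\oplus H_2(\Gamma;\Z)\longrightarrow K_0(\Cr\Gamma),\qquad
\beta_1\colon\Gamma^{\rm ab}\longrightarrow K_1(\Cr\Gamma).
\]
The map $\beta_1$ sends a group element to its class as a unitary, and is rationally injective by a theorem of Elliott and Natsume \cite{EN}. Two problems close the paper \cite{BMV}. Is $\beta_{\rm ev}$ rationally injective? Does the cokernel $Wh^{\rm top}(\Gamma)$ of $\beta_1$ vanish? Both answers are negative.

\begin{Thm}\label{main}
There is a finitely generated $2$-dimensional group $\Gamma$ with the following properties.
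\begin{itemize}
\item[(a)] It has a subgroup $\Z^2$ whose fundamental class has infinite order in $H_2(\Gamma;\Z)$ and lies in the kernel of $\beta_{\rm ev}$.
\item[(b)] The algebra $\Cr\Gamma$ contains a projection whose trace lies strictly between $0$ and $1$. In particular, $\beta_{\rm ev}$ is not surjective.
\item[(c)] The group $Wh^{\rm top}(\Gamma)$ contains an element of infinite order.
\end{itemize}
\end{Thm}

Property (b) passes to overgroups, which leads to compact examples.

\begin{Cor}\label{finite}
There are a finite aspherical $2$-complex and a closed aspherical $4$-manifold whose fundamental groups have a projection other than $0$ and $1$ in their reduced $C^*$-algebras.
\end{Cor}

Dimension $2$ is the least possible, since free groups satisfy the Baum--Connes Conjecture \cite{PV}.

Counterexamples with coefficients were found by Higson, Lafforgue and Skandalis \cite{HLS}, using Gromov's groups containing expanders \cite{Gr2}. The first counterexamples without coefficients appeared in three preprints of OpenAI. In \cite{OA1}, the Bott class of a subgroup $\Z^2$ dies in a torsion-free group. That group contains the Heisenberg group, so its dimension is at least $3$. The preprint \cite{OA2} disproves the Kadison--Kaplansky Conjecture for a finitely generated torsion-free group, and \cite{OA3} gives a projection of irrational trace for a group with torsion. To our knowledge, no $2$-dimensional counterexample was known.

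Section~\ref{s-method} states the result from which Theorem~\ref{main} is derived. Sections~\ref{s-graph} and~\ref{s-ineq} construct a labelled graph and prove an inequality for it. Sections~\ref{s-pict} and~\ref{s-group} study the group that it presents. Sections~\ref{s-transfer} and~\ref{s-final} complete the proofs.

\section{Description of the method}\label{s-method}

We let $g\in\Gamma$ act on $\ell^2\Gamma$ by $(g\xi)(x)=\xi(xg)$. The next theorem places certain infinite matrices over $\C[\Z^m]$ approximately inside a reduced group $C^*$-algebra.

\begin{Thm}\label{transfer}
There is a constant $C$ with the following property. For every $\varepsilon\in(0,1)$ there is an integer $q\ge2$ such that, for every $M\geq 2$, the following holds for all large $n_0$.

Let $m\in\{1,2\}$. For $n\ge n_0$, let $E_n=\{0,a_n,\dots,(q^n-1)a_n\}^m\subset\Z^m$, with $a_n$ a positive integer. Let $T=(T_{nn'})_{n,n'\ge n_0}$ be a tridiagonal matrix over $\C[\Z^m]$ with $\|T\|\le3$ and
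\[
\|T_{nn'}\|_1\le M,\quad \operatorname{supp}T_{nn'}\subset[-M^n,M^n]^m,\quad
\|(g-1)T_{nn'}\|\le\varepsilon\ \ (g\in E_n\cup E_{n'}).
\]
Then there is an aspherical $2$-complex, containing the torus $\T^m$ as a $\pi_1$-injective subcomplex, whose fundamental group $\Gamma$ is finitely generated and admits a row $U=(u_n)_{n\ge n_0}$ of elements of $\C\Gamma$ with $\|U\|\le1+\varepsilon$ and
\[
\|(U^*U-1)T\|+\|T(U^*U-1)\|+\operatorname{dist}(UTU^*,\Cr\Gamma)\le C\varepsilon .
\]
\end{Thm}

The relators of $\Gamma$ are the labels of the cycles in a $\Z^m$-cover $\Theta$ of a labelled graph $\Tb$. The overall design is that of \cite{OA1}, which builds on \cite{OA2}. It consists of a tower of graphs whose vertices are digit sequences, the recovery of digits from labels by two affine evaluations, random permutation tables, a covering, and operators of small trace placed on disjoint parts of the copies of that covering. We use a variant of this design and give full proofs, but these ideas are not ours.

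In \cite{OA1} the covering group is the Heisenberg group, so that short circuits of the graph do not close up in the cover. Dimension $2$ leads us to an abelian covering group. Commutators of short loops then become relators made of only a few pieces, and small cancellation is lost. Sections~\ref{s-ineq} to~\ref{s-group} overcome this difficulty. They rest on the fact that a null-homologous circuit uses each of its edges at least twice and has a branch point. The sorting of edges by multiplicity in Section~\ref{s-ineq} adapts an idea from the density model of random groups \cite{Gr1,Ol}.

\smallskip
\emph{Constants.} We use absolute constants $D$ and $L$, with $L$ much larger than $D$. Next, $\tau$, $\beta$ and $1/R$ are small rationals depending on $L$, and $\kappa$ is a small rational depending on all of these. Given $\varepsilon$, we take a large prime $Q$ and put $q=Q^{10L}$. Given $M$, we choose $h$, then $r$, then $n_0$ large. The letter $C$ denotes constants independent of all these choices. By $o(1)$ we mean a quantity that tends to $0$ as $n_0\to\infty$, uniformly in $n\ge n_0$ and in $T$.

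\part{A labelled graph}

\section{Construction of the graph $\Theta$}\label{s-graph}

\subsection{States and labels}
We begin with a finite bipartite graph $B$, whose vertices have \emph{type} $0$ or $1$. A vertex $o$ of type $1$ is joined to a vertex $o'$ by $d=\lceil Q^{1/2+\kappa}\rceil$ \emph{main} edges. A \emph{bundle} consists of $d_0=\lceil Q^\kappa\rceil$ parallel edges. At $o$ we attach fifteen \emph{loops}, each made of $h$ consecutive bundles, a path of $2h$ single edges, and $h$ more bundles.

Each loop has a direction and a \emph{shift} $\delta\in\{-1,0,1\}$. Twelve loops are indexed by $(\delta,j)\in\{-1,0,1\}\times\Z/4$. The other three are \emph{auxiliary} and have shifts $1,0,0$. In each loop we \emph{mark} one of the two middle edges. It is crossed from type $0$ to type $1$ if $\delta=1$, and the other way if $\delta=-1$. In these two cases we call it \emph{special}. The valence of $B$ is at most $2d<Q$. At every vertex we give the incident edges distinct \emph{slopes} in $\F=\Z/Q$.

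A \emph{state} is a nonzero, finitely supported sequence $x=(x_1,x_2,\dots)$ of \emph{digits} in $\F$. Its \emph{level} is the position of its last nonzero digit. At a vertex of type $i$, the digits are grouped into \emph{blocks} $(x_j,x_{j+1})$ with $j\equiv i\pmod 2$. For an incident edge $e$ of slope $\xi$, let $x^e$ be obtained by replacing each block by
\[
(x_j+\xi x_{j+1},\,x_{j+1}).
\]
At type $0$ the digit $x_1$ is left alone. Note that $x^e$ has the same level as $x$.

For each edge $e$ and each word $(x_1,\dots,x_{j-1})$, choose independently a uniformly random permutation of $\F$ fixing $0$. We say that it has \emph{depth} $j$. Let $\rho_e$ be the map that applies this permutation to the digit $x_j$, for every $j$. It preserves levels, and it preserves the first position at which two sequences differ.

Let $\Omega$ be the following graph over $B$. Its vertices are the states of level at least $n_0$ at the vertices of $B$. An edge over $e$ joins $x$, of type $0$, to $y$ when $y^e=\rho_e(x^e)$. If $e$ is special, we require instead that $y^e_j=z_j+z_{j-1}$, where $z=\rho_e(x^e)$ and $z_0=0$. This raises the level by one. Thus the level changes by at most $1+\ell/h$ along a reduced path of length $\ell$.

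The edge just described is oriented from $x$ to $y$ and has the \emph{direction} $e$ and the \emph{symbol} $(e,x_1)$. The symbols are the edges of the graph $\hat B$ obtained from $B$ by replacing each vertex of type $0$, with its edges, by $Q$ copies. The \emph{band} of a level $l$ is $\lfloor\log l/\log(1+\beta)\rfloor$. Fix an integer $I$ with $(1+\beta)^{I-4}\ge R$. The \emph{colour} of our edge is the band of the level of $x$, modulo $I$. Its \emph{label} consists of its symbol and its colour. Let $\mathbf F$ be the free group on the finite set of all such pairs.

We say that two vertices \emph{agree in $j$ digits} if they lie over the same vertex of $B$ and have the same first $j$ digits. If both move in the same direction, at most two digits of agreement are lost.

\begin{Lem}\label{recover}
Suppose that two distinct reduced paths of length $\ell$ have the same symbols. At a middle edge $e$, the two sequences $x^e$ first differ at a position $j\geq\ell/2$.
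\end{Lem}

\begin{proof}
Attach such a position $j$ to every edge of the path. Equality of the symbols gives $j\ge2$. At one end of $e$, the position $j$ is the second in its block. There the two states first differ in this block, by a vector $(-\xi w,w)$ with $w\ne0$. Any other slope therefore gives the position $j-1$. Repeating the argument, we see that the path has at most $j-2$ edges beyond that end.
\end{proof}

A vertex $x$ of level $n$ is \emph{regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] For every incident $e$ and every $j\in[n_0,n]$, at most $\kappa j$ of the first $j$ digits of $x^e$ vanish.
\item[(R2)] No reduced path of length between $1$ and $n/1000$ leads from $x$ to a vertex that agrees with $x$ in $n/30$ digits.
\end{itemize}

\begin{Lem}\label{regular}
Whatever the permutations, a proportion $1-o(1)$ of the vertices of each level in each fibre is regular. Among regular vertices, a cycle through level $n$ is longer than $n/1000$. Two distinct reduced paths of regular vertices with the same label have length at most $3s$, where $s$ is the lowest level on them.
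\end{Lem}

\begin{proof}
The proportion violating (R1) is at most $2d\sum_{j\ge n_0}2^jQ^{-\kappa j}$. If (R2) fails, write the projection of the path to $B$ as $w\gamma w^{-1}$, with $\gamma$ cyclically reduced. The two ends $x',x''$ of the lift of $\gamma$ agree in $n/40$ digits. Hence the symbols read from $x'$ along $n/100$ steps of $\gamma^{\infty}$ and of $\gamma^{-\infty}$ are periodic. (Here we allow states of any level and with infinite support.) By Lemma~\ref{recover}, the path $w$ and the symbols along $\gamma$ determine all but a bounded number of the first $n/100$ digits of $x'$. There are at most $Q^{n/400}$ possibilities for these data, so the proportion violating (R2) is $o(1)$.

The bound on cycles follows from (R2). Finally, suppose that two distinct sequences $x^e$ of levels $l\le l'$ first differ at the position $j$. The second has $j-1-l$ consecutive zeros before that position, so (R1) gives $j\le l/(1-\kappa)+1$. Lemma~\ref{recover} gives the last assertion.
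\end{proof}

\subsection{Counting patterns}
The \emph{complexity} of a finite graph is its number of components plus the sum of those valences that differ from $2$. We write $|Y|$ for the number of edges of $Y$, and we regard words as paths.

\begin{Def}
A \emph{pattern of scale $n$} consists of
\begin{itemize}
\item a subgraph $Y\subset\Omega$ without isolated vertices, whose vertices are regular and have levels in $[n,3n]$;
\item a reduced word $u$, possibly empty, whose symbols form a path in $\hat B$;
\item a map of $Y\sqcup u$ onto a graph $Z$, compatible with the maps to $\hat B$;
\item a set $V$ of vertices of $Y$ that contains all the leaves.
\end{itemize}
We require that $|Y|+|u|\le L^6n$, and that the complexities of $Y$ and $Z$ and the total valence of $V$ are at most $L^6$.

For $j\ge1$, consider the vertices of $V$ of type $j\bmod 2$ and of level greater than $j$. We partition them into \emph{$j$-classes} according to agreement in $j+1$ digits. For a class $P$, let $\deg P$ be the number of directions of edges of $Y$ at members of $P$. The \emph{exponent} of the pattern is
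\begin{equation}\label{exponent}
F=|Z|-\frac{|Y|+|u|}2+\sum_{j}\ \sum_{j\text{-classes }P}(2-\deg P).
\end{equation}
The word $u$ is \emph{$n$-rare} if it occurs in a pattern of scale $n$ with $F<-\tau n$.
\end{Def}

\begin{Lem}\label{count}
For each $n\geq n_0$, the following hold with probability at least $1-2^{-n}$.
\begin{itemize}
\item[(i)] For each $l$, at most $Q^{l-\tau n/2}$ patterns of scale $n$ have $u$ empty, top level $l$, and $F<l-\tau n$.
\item[(ii)] For each $\ell$, at most $Q^{\ell/2-\tau n/2}$ words of length $\ell$ are $n$-rare.
\item[(iii)] At most $Q^{n/2}$ cycles of regular vertices have lowest level $n$, length at most $Ln$, and no main edge.
\end{itemize}
\end{Lem}

\begin{proof}
The \emph{shape} of a pattern records the abstract graphs and the map to $Z$. It also records the levels, directions and pairwise agreements of the vertices of $V$, and one level in each component of $Y$. The shape determines $F$. There are at most $Q^{\kappa n}$ shapes. We show that the expected number of patterns of a given shape is at most
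\begin{equation}\label{firstmoment}
Q^{F+|u|/2+CL^6\kappa n}.
\end{equation}

Choose the symbols on $Z$, the colours on $u$, and the states of the vertices of $V$. There are at most $(2d)^{|Z|}Q^{|Z|/2}I^{|u|}$ choices for the first two, and $\prod_{j,P}Q^2$ for the third, up to factors independent of $n$. These data determine all levels.

Now expose the permutations in order of depth. Before stage $j$, the first $j$ digits are known at all vertices of type $j+1\bmod2$. At stage $j$, the permutations of depth $j$ or their inverses give the first $j$ digits of $x^e$ at the other end $x$ of every edge. A vertex outside $V$ has two edges with different slopes, which determine its block $(x_j,x_{j+1})$. So the data are realized by at most one pattern. We reject them as soon as a contradiction appears, and we use two kinds of constraints.

First, let $P$ be a $j$-class and $e$ one of its directions. The $j$th digit of $x^e$ for $x\in P$ is prescribed by the data. This is a condition on one permutation of depth $j$. It has probability at most $1/(Q-1)$, unless the digit to which $\rho_e$ applies is zero. Different pairs $(P,e)$ involve different permutations, unless two $j$-classes agree in $j-1$ digits. We ignore the zero digits, the stages at which two classes agree in this way, and the stages $j$ that are levels of vertices of $Y$. By (R1), and because $h$ is large, we thereby lose at most $CL^6\kappa n$ conditions.

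Secondly, let $x\notin V$ have valence $2$, no special edge, level $j$ and type $j\bmod2$. Since $x_{j+1}=0$, its two edges must produce the same $j$th digit. The $2k$ edges at $k$ such vertices of level $j$ are distinct. They therefore evaluate the permutations of depth $j$ at distinct nonzero arguments. A uniform permutation of $Q-1$ points takes $i$ prescribed values with probability at most $(3/(Q-1))^i$. Hence these $k$ conditions have joint probability at most $(9/(Q-1))^k$. Along a path without special edges the level is constant and the types alternate, so there are at least $|Y|/2-\kappa n$ such vertices in all.

Multiplying these bounds gives \eqref{firstmoment}. As $\kappa$ is small in terms of $\tau$ and $L$, Markov's inequality gives (i) and (ii). For (iii), take $Z=Y$ and $V=\emptyset$. The factor $(2d)^{|Z|}$ can then be replaced by $(30d_0)^{|Z|}$, so the expected number of cycles is at most $Q^{\tau n}$.
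\end{proof}

\subsection{Pruning and expansion}
We delete from $\Omega$ all irregular vertices, a vertex of top level from every pattern counted in Lemma~\ref{count}(i), and a vertex from every cycle counted in (iii). We also delete every vertex of level at least $L^6n$ that is the midpoint of a path labelled by an $n$-rare word. By Lemma~\ref{recover}, a given word of length $\ell$ accounts for a proportion at most $Q^{-\ell/2+C}$ of each such level. So, if the conclusions of Lemma~\ref{count} hold for all $n$, we have deleted a proportion $o(1)$ of each level of each fibre.

Fix a bundle and a level $n$. Each of the two fibres has $N=(Q-1)Q^{n-1}$ states of this level. Let $A=\sum_eA_e$ be the sum of the $d_0$ permutation matrices between them. Let $\Pi$ be the projection onto the constants, and let $1_*$ denote restriction to the surviving vertices.

\begin{Lem}\label{expand}
With probability at least $1-2^{-n}$, we have $\|1_*(A/d_0-\Pi)1_*\|\le1/3$ for every bundle.
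\end{Lem}

\begin{proof}
We follow the method of Bilu and Linial \cite{BL}. Condition on the permutations of depth less than $n$, and let $\bar A$ be the expectation of $A$. Let $P_{e,j}$ be the conditional expectation on the first $j$ digits of $x^e$. The expectation of $A_e$ is $A_eP_{e,n-1}$, and $A_e$ intertwines the operators $P_{e,j}$ at its two ends.

Split $P_{e,n-1}-\Pi$ into the differences $P_{e,j}-P_{e,j-1}$, and treat each of them at the end of type $j\bmod2$. Its range has an orthonormal basis of additive characters of $\F^n$. The last nonzero block of coefficients of these characters is $(a,a\xi)$, in position $(j,j+1)$. Different slopes $\xi$ use different characters, and the characters form a tight frame of constant $Q/(Q-1)$ on the states of level $n$. The Cauchy--Schwarz inequality, applied to each parity of $j$, gives
\[
\|\bar A-d_0\Pi\|\le3\sqrt{d_0}.
\]

Put $\alpha^2=1004\,d_0\log Q$. For sets $S,S'$ of surviving vertices in the two fibres, we claim that
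\[
|\langle(A-\bar A)1_S,1_{S'}\rangle|\le\alpha\sqrt{|S||S'|}.
\]
We may assume that $S\cup S'$ is connected in the support graph of $\bar A$, which has valence at most $d_0Q$. Let $s=|S|+|S'|$. If $s\le n/1000$, the set spans a forest in $\Omega$, whose norm is at most $2\sqrt{d_0}$, and the claim follows. For larger $s$ there are at most $Q^{1003s}$ such connected sets. By Hoeffding's inequality for sampling without replacement \cite{Ho}, each violates the claim with probability at most $2\exp(-\alpha^2s/d_0)=2Q^{-1004s}$.

We now use \cite[Lemma 3.3]{BL}. It concerns a real symmetric matrix with zero diagonal and rows of $\ell^1$-norm at most $d'$. If such a matrix satisfies an inequality like the one claimed for all disjoint sets, its norm is at most $C\alpha(1+\log(d'/\alpha))$. For $d'=2d_0$ and $Q$ large, this is less than $d_0/4$.
\end{proof}

We fix permutations for which Lemmas~\ref{count} and~\ref{expand} hold for all $n\geq n_0$. The operator $A'=1_*A1_*/d_0$ satisfies $\|A'-\Pi\|\le1/2$, and both $A'$ and its adjoint fix the constant unit vector up to $o(1)$. Hence
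\begin{equation}\label{mix}
\|A'_1\cdots A'_h-\Pi\|\le2^{-h}+o(1)
\end{equation}
for any $h$ operators of this kind or their adjoints. Moreover, the top eigenvalue of $A'^*A'$ is simple, with an eigenvector within $o(1)$ of the constant one. So one component of the pruned bundle contains a proportion $1-o(1)$ of its two fibres.

Disregard the main and marked edges for a moment. At each level, one component of the pruned graph then contains a proportion $1-o(1)$ of every fibre except the one over $o'$. We keep only these components and the surviving vertices over $o'$ that are adjacent to them, with all edges between the vertices kept.

\subsection{The covering}\label{ss-cover}
We now give each edge a \emph{value} in $\Z^m$. Edges that are neither main nor marked get the value $0$. The marked edges of the auxiliary loop of shift $1$ get the value $0$. Those of the other two auxiliary loops get two constant values that generate $\Z^m$.

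Write $T_{n,n+\delta}=M\sum_{j\in\Z/4}i^j\mu_{n,\delta,j}$, where the $\mu_{n,\delta,j}$ are positive measures of mass at most $1$. Consider the marked edges of the loop $(\delta,j)$ that start at level $n$. Give each of them independently a value with law $\mu_{n,\delta,j}$, in the direction of the loop, and delete it with the remaining probability. There are more than $2^n$ such edges. Apply Hoeffding's inequality to the Fourier transforms, on an $M^{-2n}$-net of the dual torus. It shows that we can make the choice so that the empirical measure is within $o(1)$ of $\mu_{n,\delta,j}$ in operator norm. Call the resulting graph $\Tb$.

Finally, give the main edges of level $n$ independent uniform values in $E_n$. The \emph{holonomy} of a path is the signed sum of its values. Consider a closed path of length at most $Ln$ with lowest level $n$. If its homology class is nonzero, then some main edge has a nonzero coefficient in it, since we deleted the cycles of Lemma~\ref{count}(iii). Its holonomy then vanishes with probability at most $q^{-n}$. There are at most $Q^{2Ln}$ such paths. We can therefore fix the values so that the following holds.
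\begin{equation}\label{law}
\parbox{.86\textwidth}{A closed path of zero holonomy and of length at most $L$ times its lowest level traverses each edge equally often in the two senses.}
\end{equation}

Let $\Theta\to\Tb$ be the $\Z^m$-covering defined by the values. It is connected, thanks to the auxiliary loops. We put
\[
\Gamma=\mathbf F/\langle\!\langle\text{labels of closed paths in }\Theta\rangle\!\rangle .
\]

\section{An inequality for bounded configurations}\label{s-ineq}

Let $2\le k\le L$. A \emph{configuration of scale $n$ and size $k$} consists of the following data, of total length at most $kn$.
\begin{itemize}
\item At most $k$ \emph{strands}. These are reduced paths in $\Tb$ with levels in $[n,3n]$, each declared \emph{open} or \emph{closed}. A closed strand is a nontrivial, cyclically reduced closed path of zero holonomy.
\item A reduced word $u$, whose symbols form a path in $\hat B$, and which is either empty or not $n$-rare.
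\item At most $k$ \emph{gluings}. Each matches a subpath of a strand with a subpath of a strand or of $u$ that has the inverse label. A letter is matched at most once, and two matched letters of strands never traverse the same edge of $\Tb$.
\end{itemize}
Let $N_{\rm cl}$ and $N_{\rm op}$ be the numbers of closed and open strands. Let $\ell_0$ be the number of unmatched letters of strands, and let $\ell_1$ and $\ell_2$ be the numbers of matched and unmatched letters of $u$. The \emph{defect} is
\[
\Delta=\begin{cases}(\ell_0+\ell_2)/n&\text{if }N_{\rm op}>0,\\ ((\ell_0-\ell_1)_++\ell_2)/n&\text{if }N_{\rm op}=0.\end{cases}
\]

\begin{Prop}\label{local}
Suppose that $N_{\rm cl}\ge1$.
\begin{itemize}
\item[(i)] We have $N_{\rm cl}\le C(\log k)^3(N_{\rm op}+\Delta)$.
\item[(ii)] If $N_{\rm op}=0$, or if $N_{\rm op}=1$ and $u$ is empty, then $\Delta\ge1/(C\log^2k)$.
\end{itemize}
\end{Prop}

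\begin{proof}
Let $Y$ be the union of the strands. Let $\mu(e)$ be the number of times they traverse the edge $e$, and let $Y_w$ be the union of the edges with $\mu\ge w$. We construct a pattern on each $Y_w$ and average their exponents.

\smallskip\noindent\emph{Step 1: the set $V$.}
Cut the strands into $Ck$ paths of length at most $n/2000$. Any two of them have connected intersection, by Lemma~\ref{regular}. So $Y$ has complexity at most $Ck^2$, and $\mu\le Ck$. By (R2), at most $Ck$ vertices of $Y$ agree with a given one in $n/10$ digits.

Let $V$ consist of the ends of the open strands, together with every vertex $v$ such that the vertices agreeing with $v$ in $n/6$ digits carry at least three directions in $Y$. We claim that $|V|\le Ck^2$. Choose $p$ vertices of the second kind, no two of which agree in $n/10$ digits. For each, take at most three vertices exhibiting three directions, and add the leaves of $Y$. With $Z=Y$, this gives a pattern of exponent at most $Ckn-p(n/30-2)$. After pruning, every pattern with empty word has positive exponent. Hence $p\le Ck$, which proves the claim.

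The set $V$ contains the leaves of every $Y_w$. We use the classes of $V\cap Y_w$, with degrees computed in $Y_w$, and put
\[
B_w=\sum_{j,P}(\deg P-2)_+ .
\]

\smallskip\noindent\emph{Step 2: the graph $Z$.}
The \emph{core} of a graph is what remains after repeatedly deleting vertices of valence at most $1$. Let $c_w$ be minus the Euler characteristic of the core of $Y_w$. Then $c_w\ge\max(0,-\chi(Y_w))$.

We define $Z$ as a quotient of $Y\sqcup u$. We perform the gluings and certain further identifications, to be specified. Let $X_w$ be the sum, over the edges $E$ of $Z$, of $(\#\{\text{edges of }Y_w\text{ over }E\}-2)_+$. We shall arrange that
\begin{equation}\label{ears}
X_w+B_w\ge\ell\,c_w,\qquad\text{where }\ell=\lfloor n/(C\log k)\rfloor\le n/1000 .
\end{equation}

A graph with at most $Ck^2$ vertices, all of valence at least $3$, has a cycle with at most $C\log k$ edges. So if $c_w>0$, the core of $Y_w$ contains an \emph{ear}: a path of length at least $\ell$ whose ends have valence at least $3$ and whose inner vertices have valence $2$. Remove it, and let $Y'$ be the core of the rest. This can be repeated $c_w$ times.

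Let $v_0,\dots,v_{\ell-1}$ be the first vertices of an ear. Let $\delta_i\le n/2$ be the largest integer such that two vertices of $Y'$ agree with $v_i$ in $\delta_i$ digits and have an edge of $Y'$ in the direction in which the ear leaves $v_i$. Put $\delta_i=0$ if there are no such vertices.

Suppose first that all $\delta_i\ge n/4$. Follow two such companion vertices along the ear, choosing them afresh at $v_0$ and at each vertex of $V$. They always agree with the ear in $n/6$ digits, and $Y'$ has no leaves, so they cannot turn away from the ear outside $V$. We identify the ear with its companions. This takes at most $2|V|+2$ identifications of paths. Each of the first $\ell$ edges of the ear is now identified with two edges of $Y'$, so the ear contributes $\ell$ to $X_w$.

Suppose next that some $\delta_i<n/4$. Put $\delta_{-1}=n/2+2$. Consider the pairs $(i,j)$ with $j$ of the parity of the type of $v_i$ and
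\[
\max(\delta_i,n/4)<j+1\le\delta_{i-1}-2 .
\]
There are at least $n/10$ of them. For each, the $j$-class $P$ of $v_i$ has degree at least $3$. Indeed, for $i=0$ the vertex $v_0$ has three directions. For $i>0$, the two companions of $v_{i-1}$ arrive in $P$, and they cannot both continue with the ear. We charge $(i,j)$ to the triple formed by $j$, $P$ and the direction in which the ear leaves $v_i$. By (R2), one ear charges a triple at most once. At most two ears charge it, since $Y'$ contains all ears removed later and $j+1>\delta_i$. There are at most $3B_w$ such triples, and \eqref{ears} follows.

In all we have made at most $Ck^5$ identifications of paths, so $Z$ has complexity at most $Ck^5$.

\smallskip\noindent\emph{Step 3: averaging.}
Put $\omega=2$ if $N_{\rm op}=0$, and $\omega=1$ otherwise. By \eqref{law}, we have $\mu\ge\omega$ on $Y$. Consider the pattern formed by $Y_w$, by $u$ if $w\le\omega$, by their image in $Z$, and by $V\cap Y_w$. Let $F_w$ be its exponent, with $F_w=0$ if $Y_w$ is empty. If the word is present, then $F_w\ge-\tau n$. If it is absent and $Y_w\neq\emptyset$, then $F_w$ is at least the top level of $Y_w$ minus $\tau n$.

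Let $\theta=1/\log(Ck)$ and $\Phi(w)=w^{1-\theta}$, so that $\Phi(w)\ge w/3$ for the weights that occur. For a sequence $(f_w)$, put $\langle f\rangle=\sum_{w\ge1}(\Phi(w)-\Phi(w-1))f_w$. Then $\langle F\rangle\ge-2\tau n$.

We use the following elementary inequality. If $w_1\ge w_2\ge\dots\ge0$ and $0\leq a\le\min(w_1,\sum_{i\ge2}w_i)$, then
\begin{equation}\label{concave}
\sum_{i\ge2}\Phi(w_i)-a\,w_1^{-\theta}\ge\frac\theta4\sum_{i\ge3}\Phi(w_i).
\end{equation}
If $w_3\le3w_1/4$, this follows by comparing $\Phi(w_i)$ with $w_iw_1^{-\theta}$ term by term. Otherwise it follows from $\Phi(w_1)\le\Phi(w_2)+\Phi(w_3)/3$.

For a list of weights with maximum $w_1$, put $G=\sum_i\Phi(w_i)-2\Phi(w_1)$. For an edge $E$ of $Z$, take the weights $\mu(e)$ of the edges of $Y$ over $E$, and the weight $\omega$ for each letter of $u$ over $E$. For a $j$-class $P$ of $V$, take for each direction the largest weight of an edge in that direction at a member of $P$. By \eqref{exponent},
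\[
-\langle F\rangle=\frac12\sum_EG_E+\sum_{j,P}G_P .
\]

Let $e_1$ be a heaviest edge of $Y$ over $E$. Say that $a$ of its traversals are matched with strands, $a'$ are matched with $u$, and $a''$ are unmatched. The first $a$ are matched with traversals of other edges over $E$, so \eqref{concave} applies to the edges of $Y$ over $E$. If $j_E$ letters of $u$ lie over $E$, then $a'\le j_E$ and
\[
G_E\ge\frac\theta4\sum_{i\ge3}\Phi(w_i)+\omega^{-\theta}\big((\omega-1)j_E-a''\big),
\]
where the $w_i$ are the weights of the edges of $Y$ over $E$. An edge $E$ covered only by an unmatched letter of $u$ has $G_E\ge-2$. Summing, we get
\[
\sum_EG_E\ge\frac\theta4\langle X\rangle-2n\Delta .
\]

Next, let $v\in P$ carry the heaviest edge of the class. Each traversal of that edge continues at $v$ in another direction, unless a strand ends there. So \eqref{concave} bounds $G_P$ from below by $\frac\theta4\sum_{i\ge3}\Phi(w_i)$ minus the number of ends of strands in $P$. If $l\le3n$ is the top level of $Y$, each end lies in at most $l/2$ classes. Hence
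\[
\sum_{j,P}G_P\ge\frac\theta4\langle B\rangle-lN_{\rm op}.
\]
Together with \eqref{ears}, these estimates give
\begin{equation}\label{master}
\frac{\theta\ell}8\,\langle c\rangle\le n\Delta+lN_{\rm op}-\langle F\rangle .
\end{equation}

By \eqref{law}, a closed strand does not run around a single cycle, so it uses at least three directions at some vertex. Hence $\langle c\rangle\ge c_1\ge1$. In the cases considered in (ii), we have $\langle F\rangle\ge lN_{\rm op}-2\tau n$. As $\tau$ is small in terms of $L$, \eqref{master} proves (ii).

Finally, apply \eqref{concave} to the weights of the edges at each vertex of $Y$. The sum of the resulting quantities $G$ is $-2\langle\chi(Y_\cdot)\rangle$. Each closed strand contributes at least $1$ to $\sum_{i\ge3}w_i$ at some vertex. Therefore
\[
2\langle c\rangle\ge\frac\theta{12}N_{\rm cl}-2N_{\rm op}.
\]
Inserting this in \eqref{master} and absorbing the term in $\tau$ proves (i).
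\end{proof}

\part{The group}

\section{Pictures}\label{s-pict}

A \emph{picture} is a finite family of disjoint discs on the sphere, each with a cyclic word written around it, together with disjoint arcs that match every letter with an inverse letter. All discs but at most one are \emph{cells}. A cell carries a closed path in $\Tb$ of zero holonomy. The remaining disc is the \emph{outer} disc. By van Kampen's Lemma, a word is trivial in $\Gamma$ exactly when it is the outer word of a picture.

We consider outer words that are divided into \emph{segments} of three kinds.
\begin{itemize}
\item A \emph{path segment} comes with a reduced path in $\Tb$. It is \emph{long} if its length is at least $D$ in the metric $\hat d$ that gives an edge of level $l$ the length $1/l$.
\item A \emph{connector} is a reduced word of length at most $r$.
\item A \emph{clean} segment is a reduced word of a single colour whose symbols form a path in $\hat B$. It has no rare subword, and no subword that labels a path in $\Tb$ of length greater than $10D$ times the lowest level on that path. We give its letters the level $\infty$.
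\end{itemize}
A picture is \emph{reduced} if its cells carry nontrivial cyclically reduced paths and no arc joins two traversals of the same edge of $\Tb$.

A \emph{side} $\sigma$ is a maximal family of arcs matching consecutive letters of a cell or segment with consecutive letters of a cell or segment. The two runs of letters are its \emph{banks}. Its \emph{scale} $s(\sigma)$ is the lowest level on its banks, or $0$ if a bank lies on a connector. In a reduced picture, a side of positive finite scale has at most $D_1s(\sigma)$ arcs. Here $D_1=10D$ if there is a clean segment, and $D_1=3$ otherwise, by Lemma~\ref{regular}.

Matched letters have the same colour. So a bank of a side of scale $s>0$ is either \emph{low}, with levels at most $(1+\beta)^4s$, or \emph{high}, with levels at least $Rs$.

\begin{Thm}\label{nopicture}
There is no reduced picture of either of the following kinds.
\begin{itemize}
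\item[(A)] The outer word is nonempty and consists of one or two segments, each a path segment or clean. Every side that meets it has a high bank there and its other bank on a cell.
\item[(B)] The outer word is $p_1c_1\cdots p_kc_k$, with connectors $c_i$ and path segments $p_i$, of which $p_2,\dots,p_k$ are long. Either $k\ge2$, or there is a cell.
\end{itemize}
\end{Thm}

Pictures without an outer disc are included in (B). The proof occupies the rest of this section. We argue by induction on the number of arcs. So fix a picture as in the theorem, and assume that no picture of kind (A) has fewer arcs.

\subsection{The sides of a given scale}
For $t>n_0/2$, let $\Sigma_t$ be the set of sides with $t\le s(\sigma)<2t$. Call a side \emph{tiny} if $s(\sigma)\le2t/R$. Two banks of sides of $\Sigma_t$ are \emph{linked} if they lie on the same cell or segment, and the \emph{gap} between them has length at most $t$ and meets only tiny sides. Linked banks are both low or both high.

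For $S\subset\Sigma_t$, a \emph{strand} of $S$ is a maximal chain of linked banks of sides in $S$, together with the gaps. It is \emph{closed} if it goes around a whole cell, and \emph{open} otherwise. Let $b(S)$ be the number of open strands, and let $g(S)$ be the total length of the gaps divided by $t$.

Put $n=\max(n_0,\lceil0.9t\rceil)$. Low strands have levels in $[n,3n]$. A high strand of length at most $Ln$ is not $n$-rare, either by cleanness or by the last step of the pruning. A closed high strand has length at least $Rt/2000$, and so has at least $R/(CD_1)$ banks.

Consider the plane graph whose vertices are the strands of $S$ and whose edges are the sides in $S$. Take a face of length $1$ or $2$ of one of its components. Suppose that its corners are gaps and that it does not contain the outer disc. If the gaps are empty, then either a word is not reduced or two sides should have been one. Otherwise the face encloses a smaller picture of kind (A). So no such face exists. Each open strand has only one corner that is not a gap. Euler's formula now gives
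\begin{equation}\label{euler}
|S|\le3\,\#\{\text{closed strands of }S\}+5\,b(S).
\end{equation}

Let $S$ be a set with $CD_1|S|\le L$. If it has at most one high strand, take that strand as the word $u$. Then Proposition~\ref{local}(i) and \eqref{euler} give
\begin{equation}\label{one}
|S|\le C\log^3(D_1|S|)\,\big(b(S)+g(S)\big).
\end{equation}
If it has two high strands, let $u$ be the one with more matched letters, and discard the other together with the open low strands. In the defect, the letters matched with the second high strand are offset by $\ell_1$. Writing $o(S)$ for the number of banks on open low strands, we get
\begin{equation}\label{two}
|S|\le C\log^3(D_1|S|)\,\big(b(S)+g(S)+D_1o(S)\big).
\end{equation}

Put $N=|\Sigma_t|$, $b=b(\Sigma_t)$ and $g=g(\Sigma_t)$.

\begin{Lem}\label{partition}
Let $k\ge2$, and call $H$ of the strands of $\Sigma_t$ \emph{hubs}. Then $\Sigma_t$ can be partitioned into sets $S$ of at most $k^5$ sides, each having at most two strands contained in hubs, such that
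\[
\sum_Sb(S)\le b+C(N/k+k^2H).
\]
\end{Lem}

\begin{proof}
The links make $\Sigma_t$ into a plane graph of valence at most $4$. By the planar separator theorem \cite{LT}, we can cut $CN/k$ links so as to leave connected \emph{parts} of at most $k^2$ sides. Contract the parts, and join each of them to the hubs by one edge for each of its banks on a hub. This gives a bipartite plane graph. Parts with no such bank are taken as sets $S$ and disregarded.

For each component of this plane graph, form a new graph whose nodes are its parts and its faces. Each bank gives an edge, joining its part to the face on its left. By Euler's formula, the union $\mathcal T$ of these graphs has first Betti number at most $H$. It has at most $3N$ nodes.

Flag one part on each hub, namely the part containing its first bank if the hub is open. Flag the ends of at most $H$ edges whose removal makes $\mathcal T$ a forest. Flag $CN/k^3$ further nodes so that the unflagged components have at most $k^3$ nodes. Finally, flag the branch points of the subforest spanned by the flagged nodes. We have flagged at most $C(H+N/k^3)$ nodes. Each unflagged component is a tree joined to the flagged nodes by at most two edges.

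Let the sets $S$ be the unions of the parts in these trees, together with the single sides of the flagged parts. Passing from a bank to the next one on its hub amounts to one turn around a face of the plane graph followed by one turn around a part. This can leave the banks of a tree only at one of its two attaching edges. So each $S$ has at most two strands in hubs. At most $C(N/k+k^2H)$ links have been cut, and each creates at most one open strand.
\end{proof}

\begin{Lem}\label{single}
There is a constant $C_1$, depending only on $D_1$, such that $N\le C_1(b+g)$.
\end{Lem}

\begin{proof}
In this proof $C'$ denotes constants depending only on $D_1$. We shall choose $k$ in terms of $D_1$, and we take $L$ and $R$ large enough for both values of $D_1$.

First apply Lemma~\ref{partition} with the parameter $k$. The hubs are the high strands and the low strands with more than $k^3$ banks, so $H\le b+2N/k^3$. Let $N'$ be the number of banks on the low hubs. A set $S$ that has such a bank has at most one high strand. Hence \eqref{one} gives
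\[
N'\le C'(\log k)^3\big(N/k+k^2(b+g)\big).
\]

Now apply Lemma~\ref{partition} with the parameter $k^4$, taking only the high strands as hubs. Then $H\le b+2N/k^{12}$, so $\sum b(S)\le C(N/k^4+k^8b)$. An open low strand of $S$ either lies in a strand with more than $k^3$ banks, or has at most $k^3$ banks. Thus $\sum o(S)\le N'+k^3\sum b(S)$. Summing \eqref{one} and \eqref{two}, we obtain
\[
N\le C'(\log k)^6\big(N/k+k^{11}(b+g)\big).
\]
Choose $k$ with $C'(\log k)^6\le k/2$.
\end{proof}

\subsection{Summation over the scales}
Let $s_*$ be the largest scale in the picture, and put $W=\sum_\sigma\sqrt{s(\sigma)}$. Cells and long segments have too many letters to be matched only with connectors, so $W>0$. We have
\[
\int|\Sigma_t|\,t^{-1/2}\,dt=(2-\sqrt2)\,W .
\]

Starting from an end of an open strand of $\Sigma_t$, continue along the cell or segment. One of three things happens.
\begin{itemize}
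\item[(1)] We meet only tiny sides for a length $t$.
\item[(2)] We reach the end of the segment.
\item[(3)] Within a length $t$ we meet a side $\sigma\notin\Sigma_t$ that is not tiny.
\end{itemize}
In case (3), compare $\sigma$ with the last side of the strand. Since their banks have the same or adjacent colours, the bands of their scales differ by at most $3$ modulo $I$. So either $s(\sigma)\ge Rt$, or $s(\sigma)$ is within a factor $(1+\beta)^4$ of $t$ or of $2t$. Each side is met in this way from at most four ends. The integral of the number of these ends against $t^{-1/2}dt$ is therefore at most $C(R^{-1/2}+\beta)W$.

The number of ends in case (1), and the quantity $g$, are at most $C/t$ times the number of arcs in tiny sides. The sides of positive scale contribute at most $CD_1R^{-1/2}W$ to the integral. Each connector contributes at most $Cr/\sqrt{n_0}\le1$.

An end of a segment, of level $l$, occurs in case (2) only if $t\le\min(2l,s_*)$. So it contributes at most $C\min(l,s_*)^{1/2}$. Next to an end of level $l$, a long segment has $Dl/2$ letters of level at most $2l$. Give each letter of a side of scale $s>0$ the weight $s^{-1/2}$. In a picture of kind (B) these weights add up to at most $6W$. It follows that the sum of $\sqrt l$ over the ends of the long segments is at most $CW/D$. This also bounds $k-1$. At most four ends of segments remain.

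Integrating Lemma~\ref{single}, we find
\[
W\le CC_1\big((\beta+D_1R^{-1/2})W+\sqrt{s_*}+W/D\big),
\]
where the last term is present only for kind (B). For that kind $D_1=3$, so $C_1$ does not depend on $D$, and we choose $D$ much larger than $C_1$. By the choice of $\beta$ and $R$, we conclude in both cases that
\[
W\le C_2\sqrt{s_*},\qquad C_2=CC_1 .
\]

Consequently, at most $2C_2$ sides have scale at least $s_*/4$. We can choose $t\in(s_*/2,s_*]$ so that no scale lies in $[(1+\beta)^{-4}t,t)$. Then $\Sigma_t$ is nonempty, and case (3) does not occur. The tiny sides have at most $(CC_2D_1R^{-1/2}+o(1))\,t$ arcs in all, so case (1) does not occur either. Thus each strand is a whole cell, or a whole segment up to a very small length at its ends. It has at most $2C_2$ sides, so it cannot be a long segment or a closed high strand.

For kind (A), the low strands are therefore closed, and there are at most two high strands. Taking the one with more matched letters as $u$, we obtain a configuration whose defect is at most $Cg$. As $R$ is large, this contradicts Proposition~\ref{local}(ii).

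For kind (B), the only possible open strand lies on $p_1$. If there is a closed strand, Proposition~\ref{local}(ii) gives the same contradiction. If there is none, all sides of $\Sigma_t$ join $p_1$ to itself. An innermost one bounds a face of length $1$ of the sort that we excluded before \eqref{euler}. This proves Theorem~\ref{nopicture}.\qed

\section{Asphericity and the copies of $\Theta$}\label{s-group}

Let $\mathcal C$ be the Cayley graph of $\Gamma$ with respect to the labels. Choosing a base vertex gives a label-preserving map $\Theta\to\mathcal C$, which is equivariant for a homomorphism $\Z^m\to\Gamma$. The \emph{copies} of $\Theta$ are the components of $\Gamma\times_{\Z^m}\Theta$.

\begin{Prop}\label{embed}
\leavevmode
\begin{itemize}
\item[(i)] Suppose that the label of a path $p$ in $\Theta$ equals, in $\Gamma$, a reduced word $c$ of length at most $r$. Then $c$ labels a path in $\Theta$ with the same ends as $p$. In particular, $\Theta$ embeds in $\mathcal C$, the group $\Z^m$ embeds in $\Gamma$, and $\mathcal C$ has girth greater than $r$.
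\item[(ii)] Let $X$ be the double mapping cylinder of the labelling map from $\Tb$ to the rose of $\mathbf F$ and of a map $\Tb\to\T^m$ defining the covering. Then $X$ is an aspherical $2$-complex with fundamental group $\Gamma$.
\item[(iii)] There is no sequence of $k\ge2$ distinct copies, with vertices $x_i,y_i$ in the $i$th copy, such that $\hat d(x_i,y_i)\ge D$ for $i\ge2$ and $y_i$ is within distance $r$ of $x_{i+1}$ in $\mathcal C$ for all $i\in\Z/k$.
\end{itemize}
\end{Prop}

\begin{proof}
We use three moves, each of which lowers the number of arcs in a picture. A backtrack in a cell or path segment can be cancelled. If an arc joins two traversals of the same edge on different cells, or on a cell and a path segment, the two can be merged. In the second case the segment keeps its ends in $\Theta$.

For the third move, suppose that such an arc joins a cell or path segment to itself. It cuts off a subpicture not containing the outer disc, so the subpath $p'$ next to this subpicture has trivial label in $\Gamma$. If $p'$ has zero holonomy, we can split off the subpicture together with a cell carrying $p'$.

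(i) Take a counterexample and a picture for it with the fewest arcs. In the third move $p'$ has zero holonomy, since otherwise it would give a smaller counterexample. So the picture is reduced. By Theorem~\ref{nopicture}(B) it has no cell, and the label of $p$ freely reduces to $c$. This is a contradiction. The third move is therefore always available from now on.

(ii) Since $\Theta$ is connected, $\pi_1X=\Gamma$. By (i), the universal cover of $X$ is obtained from $\mathcal C$ by attaching, along each copy, the mapping cylinder of $\Theta\to\mathbb R^m$. Its second homology group is thus the kernel of
\[
\bigoplus_{\text{copies}}H_1(\Theta)\longrightarrow H_1(\mathcal C).
\]
An element of this kernel is represented by an identity among conjugates of relators, and hence by a picture without outer disc. The first two moves preserve the element represented. The third writes it as a sum of translates of the elements represented by two smaller pictures. A smallest picture representing a nonzero element would therefore be reduced, contradicting Theorem~\ref{nopicture}(B).

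(iii) Join $x_i$ to $y_i$ by a path in the $i$th copy, and choose these paths and a picture with the fewest arcs. An arc joining two different path segments cannot join traversals of the same edge, because the copies are distinct. So the picture is reduced and of kind (B).
\end{proof}

\begin{Cor}\label{deep}
One can remove from each copy a set of vertices that is empty or a $\hat d$-ball of radius $2D$, in such a way that the remaining vertices of different copies are more than $r$ apart in $\mathcal C$.
\end{Cor}

\begin{proof}
Consider a finite family of copies. The \emph{contact set} of a member consists of its vertices within distance $r$ of another member. If every contact set had $\hat d$-diameter greater than $2D$, we could pass from copy to copy, always leaving at $\hat d$-distance at least $D$ from the point of entry. The first repetition of a copy would contradict Proposition~\ref{embed}(iii). So some contact set is empty or lies in a ball of radius $2D$. Remove that ball from its copy, drop the copy from the family, and continue. The general case follows by compactness, since $\hat d$-balls are finite.
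\end{proof}

We call the remaining vertices \emph{deep}, and write $\mathcal D\subset\Gamma$ for the set of their images. Each copy has at most $Q^{5Dn}$ vertices of level $n$ that are not deep.

Let $s_{e,x,c}\in\mathbf F$ be the label with main direction $e$, digit $x$ and colour $c$. Put
\[
a=\frac1{d(d-1)}\sum_{x,c}\ \sum_{e\ne e'}s_{e,x,c}^{-1}\,s_{e',x,c}\ \in\ \C\mathbf F .
\]

\begin{Prop}\label{rest}
The compression of $a$ to $\ell^2(\Gamma\smallsetminus\mathcal D)$ has norm at most $1/4$.
\end{Prop}

\begin{proof}
Suppose not. We construct a closed path that is clean.

For some colour $c$, the corresponding part $A$ of $d(d-1)a$ has norm greater than $d^2/(5I)$ on a finite subset of $\Gamma\smallsetminus\mathcal D$. By \cite[Lemma 3.3]{BL}, there are disjoint finite sets $U_1,U_2\subset\Gamma\smallsetminus\mathcal D$ with
\[
\langle A1_{U_1},1_{U_2}\rangle\ge\frac{d^2}{\log^2Q}\sqrt{|U_1||U_2|}.
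\]
The matrix $A$ is the adjacency matrix of a union of \emph{cliques} $\{gs_{e,x,c}:e\text{ main}\}$. Each clique has $d$ elements, and each element lies in $dQ$ cliques. Sort the cliques dyadically by their numbers of elements in $U_1$ and $U_2$. We find integers $k_1,k_2\ge1$ and a family of $J$ cliques, each with at least $k_i$ elements in $U_i$, such that the numbers $m_i=Jk_i/|U_i|$ satisfy
\[
k_1k_2m_1m_2\ge d^4/\log^{10}Q .
\]
Retain $k_i$ elements of $U_i$ in each clique. Repeatedly discard elements of $U_i$ that lie in fewer than $m_i/8$ cliques, and cliques left with fewer than $k_i/2$ elements of $U_i$. For each $i$ this costs fewer than $J/4$ cliques, so some remain.

If $m_1,m_2\ge16$, walk alternately between $U_1$ and $U_2$, changing the clique at each step. If, say, $m_1<16$, then $k_2m_2\ge d^3/(16\log^{10}Q)$. This forces $k_2,m_2\ge16$, and we walk within $U_2$ in the same way. In both cases, since $d\geq Q^{1/2+\kappa}$, there are at least $Q^2$ choices for every four consecutive letters. We obtain a random reduced path in a finite part of $\mathcal C$, of colour $c$, whose symbols form a path in $\hat B$. Given the past, the next $\ell$ letters spell a prescribed word with probability at most $Q^{2-\ell/2}$.

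We now use a counting argument in the style of \cite{Ro}. Let $p_i$ be the probability that the first $i$ letters contain no rare subword. By Lemma~\ref{count}(ii),
\[
p_{i+1}\ge p_i-\sum_{n\ge n_0}\ \sum_{\ell\le L^6n}Q^{2-\tau n/2}\,p_{i+1-\ell}.
\]
Since $\sum_{n,\ell}2^\ell Q^{2-\tau n/2}\le1/2$, induction gives $p_{i+1}\ge p_i/2>0$. So there are arbitrarily long paths without rare subwords. One of them contains a simple closed path. Let $v$ be its label.

We claim that $v$ is clean. Otherwise a subword of length between $10Ds$ and $11Ds$ labels a path $p$ in a copy, passing through level $s$. We may assume that the ends of $p$ are within one step of vertices that lie in $U_1\cup U_2$, and these are not deep.

If $p$ were a geodesic of $\Theta$, its ends would be at $\hat d$-distance at least $5D$. This is impossible, since the vertices that are not deep form a set of diameter at most $4D$. So some subpath $u$ of $p$ forms a cycle of $\Theta$ with a shorter path. Take this cycle as a closed strand, and glue it to the word $u$. The resulting configuration has defect $0$, contradicting Proposition~\ref{local}(ii). This proves the claim.

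A picture for $v$ with the fewest arcs is reduced. No arc joins the outer disc to itself, because the closed path is simple. So the picture is of kind (A), contradicting Theorem~\ref{nopicture}.
\end{proof}

\part{Application to the Baum--Connes Conjecture}

\section{Proof of Theorem \ref{transfer}}\label{s-transfer}

By Proposition~\ref{embed}, it remains to construct $U$. Complete $\Theta$ to a Schreier graph $\Theta^+$ of $\mathbf F$ by attaching trees. Let $\pi$ be the representation of $\mathbf F$ on $\ell^2\Theta^+$.

Let $\mathcal O$ be the set of vertices of $\Theta$ over $o$, and let $N_n$ be the number of vertices of $\Tb$ over $o$ of level $n$. Define an isometry
\[
J\colon\bigoplus_{n\ge n_0}\ell^2\Z^m\longrightarrow\ell^2\mathcal O
\]
by sending a vector in the $n$th summand to $N_n^{-1/2}$ times that vector over each of these vertices.

For the loop $(\delta,j)$, let $y_{\delta,j}\in\C\mathbf F$ be $d_0^{-2h}$ times the sum of all words whose directions go once around the loop. Put
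\[
y=M\sum_{\delta,j}i^jQ^{|\delta|/2}\,y_{\delta,j}.
\]
The compression of $\pi(y_{\delta,j})$ to $\mathcal O$ is a product of $h$ bundle operators, the operator of the path of single edges, and $h$ more bundle operators. By \eqref{mix}, the two outer products approximate the projections onto the constants at each level. Between these projections, the middle operator has the entries $Q^{-|\delta|/2}\mu_{n,\delta,j}+o(1)$, by Subsection~\ref{ss-cover}. For $h$ and $n_0$ large, we obtain
\begin{equation}\label{y}
\|1_{\mathcal O}\,\pi(y)\,1_{\mathcal O}-JTJ^*\|\le\varepsilon .
\end{equation}

Put $\eta=(QI/(d(d-1)))^{1/2}$. For $Q$ large, $\eta\le\varepsilon/6$. Haagerup's inequality \cite[Lemma 1.4]{Ha} shows that $a$ has norm at most $3\eta\le1/2$ in the regular representation of a free group. Let $f$ be the continuous function that equals $0$ on $(-\infty,1/2]$, equals $1$ on $[1,\infty)$, and is affine in between. Put
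\[
x=f(a)\,y\,f(a)\in C^*\mathbf F .
\]

The operator $\pi(f(a))$ vanishes on every free orbit of the subgroup generated by the main labels. A word occurring in $y$ contains no main label. It can lead from one non-free orbit to another only along a path in $\Theta$ from $\mathcal O$ to $\mathcal O$. Hence $\pi(y)$ can be replaced by its compression to $\mathcal O$ in the formula for $\pi(x)$.

On $\mathcal O$, the operator $\pi(a)$ averages over the $d(d-1)$ paths of length two along main edges. At level $n$ these paths have holonomy in $E_n-E_n$, and a proportion $o(1)$ of them has been deleted. The part of $\pi(a)1_{\mathcal O}$ that lands in the attached trees has norm at most $2\eta$. The hypothesis on $T$ therefore gives $\|(1-\pi(a))JT\|\le C\varepsilon$, and the same for $T^*$. Since $|1-f(t)|\le2|1-t|$, it follows from \eqref{y} that
\begin{equation}\label{x}
\|\pi(x)-JTJ^*\|\le C\varepsilon .
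\end{equation}

Choose a polynomial $f_1$ so close to $f$ on $[-\|a\|_1,\|a\|_1]$ that the difference, multiplied by $1+\|y\|_1$, is at most $\varepsilon$. Then $x_1=f_1(a)\,y\,f_1(a)$ is within $C\varepsilon$ of $x$. Let $r_1$ bound the lengths of the words occurring in $f_1(a)$ and in $x_1$, and take $r=4r_1$. These choices depend on neither $T$ nor $n_0$.

Induce $\pi$, $J$ and $T$ from $\Z^m$ to $\Gamma$, keeping the same notation. Let ${\rm pr}\colon\Gamma\times_{\Z^m}\Theta^+\to\mathcal C$ be the natural covering map, and let $O$ be the $r_1$-neighbourhood of the deep vertices. By Corollary~\ref{deep} and Proposition~\ref{embed}(i), the map ${\rm pr}$ is injective on their $2r_1$-neighbourhood. So $\mathcal V={\rm pr}_*1_O$ is isometric on $\ell^2O$, and $\mathcal V\pi(x_1)\mathcal V^*$ is the compression of $x_1\in\Cr\Gamma$ to ${\rm pr}(O)$.

On vectors supported outside ${\rm pr}(O)$, the operator $f_1(a)$ coincides with $f_1$ of the compression of $a$ to $\Gamma\smallsetminus\mathcal D$. By Proposition~\ref{rest}, $f$ vanishes on the spectrum of that compression. Hence $x_1$ is within $C\varepsilon$ of its compression to ${\rm pr}(O)$. With \eqref{x}, this gives
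\begin{equation}\label{V}
\|x_1-\mathcal VJTJ^*\mathcal V^*\|\le C\varepsilon .
\end{equation}

Finally, let $e_n\in\C[\Z^m]$ be the average over $E_n$, and let $e=\operatorname{diag}(e_n)$. Then $eT$, $e^*T$, $Te$ and $Te^*$ are all within $C\varepsilon$ of $T$. Put $U={\rm pr}_*Je$. It commutes with left translations, and its entries lie in $\C\Gamma$.

On each copy, the level $n$ part of $(1-1_O)Je$ has Hilbert--Schmidt norm at most $(Q^{5Dn}q^{-n}/N_n)^{1/2}$. On the vertices over $o$ of level $n$, the operator ${\rm pr}_*$ has norm $N_n^{1/2}$. Therefore
\[
\|U-\mathcal VJe\|+\|(1-1_O)Je\|\le2\sum_{n\ge n_0}(Q^{5D}/q)^{n/2}=o(1).
\]
Thus $\|U\|\le1+o(1)$ and $U^*U=e^*e+o(1)$. Together with \eqref{V}, this proves Theorem~\ref{transfer}.\qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{finite}}\label{s-final}

We identify $\Cr\Z^m$ with the continuous functions of $z\in\mathbb R^m/\Z^m$. Fix $\varepsilon$ small, take $q$ from Theorem~\ref{transfer}, and put $R_n=q^{4n}$. Choose smooth functions $\varphi,\psi\ge0$ on $[0,\infty)$ with $\varphi^2+\psi^2=1$, such that $\varphi=1$ on $[0,1/8]$ and $\varphi=0$ on $[1/4,\infty)$. For $t\ge0$, put
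\[
c_n(t)=\varphi(R_{n-1}t)\,\psi(R_nt).
\]
Then $c_nc_{n'}=0$ when $|n-n'|\ge2$, and $\sum_{n\ge k}c_n(t)^2=\varphi(R_{k-1}t)^2$ for $t>0$. As $t\to0$, the vector $(c_n(t))_n$ moves off to infinity. Passing a class to infinity along a tower in this way is the mechanism of \cite{OA1}.

Each entry of the two matrices $T$ below is a sum of at most two translates of functions $\phi(R_nz)$. Here $\phi$ ranges over a fixed finite set of smooth, compactly supported functions. The Fourier coefficients of these entries are therefore bounded in $\ell^1$, and their tails beyond $R_n^2$ are $o(1)$. So Theorem~\ref{transfer} applies after a truncation, which only changes the constant $C$.

\subsection{The Bott class}
Let $m=2$ and $a_n=1$. Near $0$, regard $z$ as a complex number, and put
\[
T_{nn'}=\Big(\frac z{|z|}-1\Big)\,c_n(|z|)\,c_{n'}(|z|).
\]
On the support of this function, the elements of $E_n\cup E_{n'}$ are within $o(1)$ of $1$. Let $\Gamma_1$ and $U$ be given by Theorem~\ref{transfer}.

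For a contraction $Y$, consider the projection
\[
p(Y)=\begin{pmatrix}Y^*Y&Y^*(1-YY^*)^{1/2}\\(1-YY^*)^{1/2}Y&1-YY^*\end{pmatrix}.
\]
It is equivalent to $p_0=\operatorname{diag}(1,0)$, and it equals $p_0$ when $Y$ is unitary.

At a point $z\ne0$, the operator $1+T$ is the identity on the orthogonal complement of the vector $(c_n(|z|))_n$. On that vector it acts by the scalar
\[
Y_0(z)=1+\Big(\frac z{|z|}-1\Big)\varphi(R_{n_0-1}|z|)^2 .
\]
It is thus a contraction, and it is unitary outside the annulus on which $0<\varphi(R_{n_0-1}|z|)<1$. On that annulus the vector has only its $n_0$th coordinate. So $p(1+T)-p_0$ has a single nonzero entry $b=p(Y_0)-p_0$, in position $(n_0,n_0)$. The function $Y_0$ maps the annulus onto the unit disc with degree $\pm1$ relative to the boundary. Hence $[p_0+b]-[p_0]$ is a Bott generator of $K_0(\Cr\Z^2)$.

As $\varepsilon\to0$, the map $S\mapsto USU^*$ becomes multiplicative on any fixed $*$-polynomials in $T$ without constant term. Choose a contraction $Y\in\Cr\Gamma_1$ within $C\varepsilon$ of $1+UTU^*$. By the Weierstrass theorem, $p(Y)$ is then close to $p_0+ubu^*$, where $u=u_{n_0}$. Likewise, $u^*ub$ is close to $b$.

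Rescale $u$ slightly so that it is a contraction. Its standard unitary dilation has entries in $\Cr\Gamma_1$, and it conjugates $(p_0+b)\oplus p_0$ to a projection close to $p(Y)\oplus p_0$. For $\varepsilon$ small, we conclude that $[p_0+b]=[p(Y)]=[p_0]$. So the Bott class vanishes in $K_0(\Cr\Gamma_1)$.

\subsection{A projection}
Let $m=1$ and $z_1=1/R_{n_0}$. Put $a_n=1$ for $n\le2n_0$, and $a_n=R_{n_0}$ for $n>2n_0$. For $z\in(0,z_1)$, let $t=\min(z,z_1-z)$, and put
\[
v_{n_0}(z)=\psi(R_{n_0}t),\qquad v_n(z)=c_n(t)\quad(n>n_0).
\]
Extend these functions by $0$ to the circle. Then $T=(v_nv_{n'})$ is a projection of rank one over $(0,z_1)$ and of rank zero elsewhere. Its trace is $z_1$.

For $n\le2n_0$, the elements of $E_n$ are within $o(1)$ of $1$ on the whole interval. For $n>2n_0$, they equal $1$ at both endpoints, and they are within $o(1)$ of $1$ on the support of $v_n$. Let $\Gamma_2$ and $U$ be given by Theorem~\ref{transfer}.

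The operator $UT$ is almost isometric on the range of $T$. Its range projection lies in the von Neumann algebra of $\Gamma_2$ and has trace $z_1$. It is within $C\varepsilon$ of $UTU^*$, and hence of $\Cr\Gamma_2$. By functional calculus, $\Cr\Gamma_2$ contains a projection at distance less than $1$ from it. That projection also has trace $z_1\in(0,1)$.

\subsection{Proof of Theorem \ref{main}}
Put
\[
\Gamma=(\Gamma_2*\Gamma_1)*_{\Z^2}\Gamma_1 .
\]
Glue the three aspherical $2$-complexes along a point and along the torus. By Whitehead's theorem, the result is an aspherical $2$-complex with fundamental group $\Gamma$.

The torus is a subcomplex and there are no $3$-cells, so its fundamental class has infinite order in $H_2(\Gamma;\Z)$. By \cite[Section 11]{BMV}, $\beta_{\rm ev}$ sends this class to the image of the Bott class, up to sign. That image is zero, which proves (a).

The projection in $\Cr\Gamma_2\subset\Cr\Gamma$ gives (b), since the trace is integral on the image of assembly for a torsion-free group \cite{BCH}.

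For (c), we use Pimsner's exact sequence \cite{Pi}:
\[
\begin{gathered}
K_1(\Cr(\Gamma_2*\Gamma_1))\oplus K_1(\Cr\Gamma_1)\longrightarrow K_1(\Cr\Gamma)\overset\partial\longrightarrow K_0(\Cr\Z^2)\\
\longrightarrow K_0(\Cr(\Gamma_2*\Gamma_1))\oplus K_0(\Cr\Gamma_1).
\end{gathered}
\]
The Bott class dies in both factors, so it lies in the image of $\partial$. The map $\partial$ vanishes on the classes of group elements, because the two factors generate $\Gamma$. Hence a preimage of the Bott class has infinite order in $Wh^{\rm top}(\Gamma)$.\qed

\subsection{Proof of Corollary \ref{finite}}
Collapsing a maximal tree of $\Tb$ turns the complex $X$ for $\Gamma_2$ into an aspherical presentation. Its generators are the labels and a generator of $\Z$. It has one relator for each edge outside the tree.

This presentation can be made recursive. We may take the truncated matrix $T$ to have computable coefficients in $\mathbb Q(i)$. The permutations are required to avoid two decidable events for each $n$. Each event depends on finitely many choices and has probability at most $2^{-n}$. The sum of the conditional probabilities of these events is therefore computable, and we can fix the permutations one at a time while keeping it below $1$. The same applies to the values of the main edges. The pruning, the large components, the marked values and a maximal tree are found level by level by finite searches.

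Sapir \cite{Sa} proved that a finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation. As explained there, Davis's reflection trick then embeds it in the fundamental group of a closed aspherical $4$-manifold. An inclusion of groups induces an inclusion of reduced $C^*$-algebras, so the projection persists.\qed

\begin{Rem}
The class in Theorem~\ref{main}(a) remains nonzero in the $K$-theory of the maximal $C^*$-algebra, by the theorem of Hanke and Schick \cite{HS}. Our examples thus do not affect the Novikov Conjecture. We do not know whether (a) and (c) can be achieved with a finite classifying $2$-complex.
\end{Rem}

\begin{thebibliography}{BMV}

\bibitem[BCH]{BCH} P. Baum, A. Connes and N. Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994), 241--291.

\bibitem[BMV]{BMV} H. Bettaieb, M. Matthey and A. Valette, \emph{Unbounded symmetric operators in $K$-homology and the Baum--Connes Conjecture}, arXiv:math/0412364.

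\bibitem[BL]{BL} Y. Bilu and N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006), 495--519.

\bibitem[EN]{EN} G. Elliott and T. Natsume, \emph{A Bott periodicity map for crossed products of $C^*$-algebras by discrete groups}, $K$-Theory 1 (1987), 423--435.

\bibitem[Gr1]{Gr1} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Gr2]{Gr2} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem[Ha]{Ha} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem[HS]{HS} B. Hanke and T. Schick, \emph{The strong Novikov conjecture for low degree cohomology}, Geom. Dedicata 135 (2008), 119--127.

\bibitem[HLS]{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002), 330--354.

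\bibitem[Ho]{Ho} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem[LT]{LT} R. Lipton and R. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980), 615--627.

\bibitem[Ol]{Ol} Y. Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004), 595--679.

\bibitem[OA1]{OA1} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{A torsion-free counterexample to the Kadison--Kaplansky projection conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[OA3]{OA3} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026, github.com/openai/math.

\bibitem[Pi]{Pi} M. Pimsner, \emph{$KK$-groups of crossed products by groups acting on trees}, Invent. Math. 86 (1986), 603--634.

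\bibitem[PV]{PV} M. Pimsner and D. Voiculescu, \emph{$K$-groups of reduced crossed products by free groups}, J. Operator Theory 8 (1982), 131--156.

\bibitem[Ro]{Ro} M. Rosenfeld, \emph{Another approach to non-repetitive colorings of graphs of bounded degree}, Electron. J. Combin. 27 (2020), P3.43.

\bibitem[Sa]{Sa} M. Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. 27 (2014), 1--42.

\end{thebibliography}

\end{document}
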